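\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\renewcommand{\theenumi}{(\roman{enumi})}
\renewcommand{\labelenumi}{\theenumi}
\renewcommand{\hat}{\widehat}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Top}{\mathrm{Top}}
\newcommand{\Cov}{\mathrm{Cov}}
\newcommand{\TMF}{\mathit{TMF}}
\newcommand{\Oinf}{\Omega^{\infty}}
\newcommand{\Sinfp}{\Sigma^{\infty}_{+}}
\DeclareMathOperator{\Ho}{Ho}
\DeclareMathOperator{\Hom}{Hom}
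\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\St}{St}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator*{\hocolim}{hocolim}

\title{Transfers, stable operations, and deloopings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We prove that an unstable cohomology operation is stable if and only if it commutes with transfers along finite covers, provided that its target is Landweber exact, or Noetherian of finite chromatic height, or $T(n)$-local. This applies integrally to complex cobordism, real $K$-theory, and periodic topological modular forms. We also prove Quillen's transfer conjecture at each chromatic height: monochromatic spaces with transfers, with no higher coherences imposed, form a category equivalent to the homotopy category of $T(n)$-local spectra.
\end{abstract}

\tableofcontents

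\section{Introduction}

Every spectrum $X$ assigns to a finite cover $\pi\colon A'\to A$ a transfer map
\[
\pi_!\colon X^0(A')\to X^0(A).
\]
With these maps, $X^0(-)$ is a functor on the homotopy category of $\Cov$, the category of spans $A\twoheadleftarrow A'\to B$ whose backward map is a finite cover. Reeh, Schlank, and Stapleton \cite{RSS1,RSS2} use $\Cov$ as an elementary approximation to the category of suspension spectra. They extend the evaluation map on free loop spaces to $\Cov$, and they find that it extends further to all stable maps between classifying spaces of finite groups after $p$-completion, but not integrally. This leads to a basic question: how much of stable homotopy theory does $\Ho(\Cov)$ determine?

For representable functors this is an old problem. The \emph{transfer conjecture}, usually attributed to Quillen (see \cite{AdamsILS,KL}), predicts that a space $Z$ for which $[-,Z]$ has transfers is an infinite loop space. Its counterpart for maps predicts that an operation $X^0\to Y^0$ which commutes with transfers is stable. Madsen, Snaith, and Tornehave \cite{MST} proved the statement for maps in the case of topological $K$-theory. Kraines and Lada \cite{KL} then showed that the conjecture is false in general, with an example built from Eilenberg--Mac Lane spaces.

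We show that the $K$-theory result is the first case of a phenomenon that occurs at every chromatic height. A spectrum $Y$ has \emph{finite height} if, for each prime $p$, it annihilates some nonzero finite $p$-torsion spectrum. It has \emph{bounded torsion} if, for each self-map $v\colon\Sigma^kW\to W$ of a finite spectrum, the kernels of the iterates of $v$ on $Y_*W$ stabilize. The second condition holds for every ring spectrum with Noetherian coefficients.

\begin{theorem}\label{thmIntroOps}
Let $X$ be a connective spectrum. Let $Y$ be a spectrum that is Landweber exact, or has finite height and bounded torsion. For a natural transformation $\theta\colon X^0(-)\to Y^0(-)$ on finite complexes, the following are equivalent:
\begin{enumerate}
\item\label{itemStable} $\theta$ extends to a stable operation $X^*(-)\to Y^*(-)$.
\item\label{itemAll} $\theta$ commutes with the transfer along every finite cover.
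\item\label{itemPrime} $\theta$ is additive and commutes with the transfer along every cyclic cover of prime degree.
\end{enumerate}
Moreover, the extension in \ref{itemStable} is unique.
\end{theorem}

There is no localization or completion in this statement. The target may be any suspension of $MU$, $BP$, $KU$, $KO$, $\TMF$, a Johnson--Wilson theory, or a Morava $E$- or $K$-theory. In particular, the connective cover of each of these theories is determined by its degree zero part as a functor on $\Ho(\Cov)$ (Corollary \ref{corRigid}).

The second theorem concerns one height at a time, and includes the conjecture for spaces. We write $T(n)$ for the telescope of a $v_n$-self-map of a finite $p$-local spectrum of type $n$, and $\Phi_n$ for the Bousfield--Kuhn functor. Recall that $K(n)$-local spectra are $T(n)$-local. Spaces concentrated in a range of heights are understood in the sense of Bousfield (Definition \ref{defHeights}); in particular, they are highly connected.

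\begin{theorem}\label{thmIntroSpaces}
Fix a prime $p$ and an integer $n\geq 1$.
\begin{enumerate}
\item\label{itemLocal} If $X$ is any spectrum and $Y$ is $T(n)$-local, then $\Oinf$ is a bijection from $[X,Y]$ to the set of homotopy classes of maps $\Oinf X\to\Oinf Y$ that preserve transfers.
\item\label{itemLog} Every connected space with transfers $Z$ admits a transfer-preserving map
\[
\ell_Z\colon Z\to\Oinf\Phi_nZ
\]
that is an isomorphism on $v_n$-periodic homotopy groups. Every transfer-preserving map $Z\to\Oinf Y$ with $Y$ being $T(n)$-local is $\Oinf g\circ\ell_Z$ for a unique $g\in[\Phi_nZ,Y]$.
\item\label{itemEquiv} The homotopy category of $T(n)$-local spectra is equivalent to the category of spaces with transfers concentrated in height $n$ and homotopy classes of transfer-preserving maps. Every such space has an infinite loop structure that induces the given transfers.
\item\label{itemTwo} If $n\geq2$, then every space with transfers concentrated in heights $n-1$ and $n$ is an infinite loop space.
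\end{enumerate}
\end{theorem}

The main input is the theorem of Bousfield and Kuhn \cite{Bousfield87,Kuhn89,Bousfield01} that $T(n)$-localization factors through $\Oinf$. The injectivity in Theorem \ref{thmIntroSpaces}\ref{itemLocal} is a well-known consequence of their theorem. The resulting projection from unstable to stable operations was studied by Rezk \cite{Rezk} and by Stacey and Whitehouse \cite{SW}. What we add is that its image is cut out by transfers alone. The map $\ell_Z$ is modeled on Rezk's logarithm for the units of an $E_\infty$-ring spectrum, but its construction does not presuppose a delooping of $Z$.

Theorem \ref{thmIntroOps} requires a further argument, since localization at a ring spectrum involving several heights does not factor through $\Oinf$ \cite{CSY}. In fact, the theorem is false for general theories of finite height (Example \ref{exampleFail}). Our results on spaces are less complete than those on operations. In \ref{itemTwo} we do not show that the infinite loop structure induces the given transfers, and we do not settle the conjecture for highly connected spaces involving three or more heights.

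\subsection{Transfers and the Bousfield--Kuhn functor}

Let $Z$ be a connected space with transfers, and let $x\colon A\to Z$ be a map from a connected space. Transferring $x$ along the universal $j$-fold cover gives maps $A^j_{h\Sigma_j}\to Z$. We show that these determine a single homotopy class
\[
\hat x\colon \Oinf_0\Sinfp A\to Z,
\]
where $\Oinf_0$ denotes the base component. The transfers themselves force the relevant $\lim^1$ term to vanish, and this is why no coherence hypothesis is needed. Applying $\Phi_n$ to $\hat x$ produces a map of spectra $\Sinfp A\to\Phi_nZ$, which is the logarithm of $x$. In Section \ref{secLocal}, we deduce Theorem \ref{thmIntroSpaces} from the naturality of this construction with respect to spans.

\subsection{Transfers and integral cohomology theories}

Let $I$ denote Brown--Comenetz duality. For $Y$ as in Theorem \ref{thmIntroOps}, we show that every nonzero $Y$-homology class of a finite spectrum is detected rationally or by a telescope. The hypotheses on $Y$ are inherited by $IIY$ and by the cofiber of $Y\to IIY$. It follows that $IIY$ is a retract of a product of rational and $T(n)$-local spectra, with $n$ and $p$ varying. This is a relative of Hovey's splitting of $BP^\wedge_p$ off the product of its $K(n)$-localizations \cite{Hovey}; see also \cite{BS}. Thus an operation that commutes with transfers has a stable extension with values in $IIY$. Uniqueness of extensions for the cofiber then shows that the extension takes values in $Y$. The details are in Section \ref{secIntegral}.

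\section{Covering maps and the Bousfield--Kuhn functor}\label{secLocal}

In this section we fix $p$ and $n\geq1$, and we write $\Phi=\Phi_n$ and $L=L_{T(n)}$. Spaces have the homotopy type of CW complexes, and $[A,Z]$ denotes free homotopy classes. We use the following properties of $\Phi$ \cite{Bousfield01,Kuhn08}. It is a functor from the homotopy category of pointed spaces to that of $T(n)$-local spectra. A map becomes an equivalence under $\Phi$ if and only if it is an isomorphism on $v_n$-periodic homotopy groups. Finally, there are natural isomorphisms
\[
\Phi\Oinf_0X\cong\Phi\Oinf X\cong LX.
\]
We will only apply $\Phi$ to maps from connected spaces to connected $H$-spaces, for which free and based homotopy classes agree.

\begin{definition}
A \emph{Mackey functor} is a contravariant functor $F$ from $\Ho(\Cov)$ to abelian groups that takes finite disjoint unions to products. For a span $\sigma=(A'\xleftarrow{\pi}A''\xrightarrow{g}A)$ we write $\sigma^*=\pi_!g^*$. A \emph{space with transfers} is a connected space $Z$ together with an extension of $[-,Z]$ to a Mackey functor. A map \emph{preserves transfers} if it induces a natural transformation on $\Ho(\Cov)$.
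\end{definition}

The transfers along $A\sqcup A\to A$ and $\emptyset\to A$ are the addition and the zero of $F(A)$. Hence a map that preserves transfers is additive, and a space with transfers is an $H$-space. Every spectrum $Y$ gives a Mackey functor $Y^0$, because a span $\sigma$ induces a stable map $\sigma_*\colon\Sinfp A'\to\Sinfp A$; see \cite[Chapter 4]{AdamsILS}. We call a Mackey functor \emph{representable} if it is $Y^0$ for a spectrum $Y$, or $[-,Z]$ for a space with transfers $Z$.

\subsection{The construction of $\ell_Z$}

The space $B_j(A)=A^j_{h\Sigma_j}$ classifies spans $C\twoheadleftarrow C'\to A$ whose cover has $j$ sheets. For a Mackey functor $F$ and $x\in F(A)$, let
\[
t_j(x)\in F(B_j(A))
\]
be the image of $x$ under the universal such span. If $c\colon C\to B_j(A)$ classifies $\sigma$, then $c^*t_j(x)=\sigma^*x$.

Now assume that $A$ is connected and has a basepoint. Write $x_0$ for the restriction of $x$ to the basepoint, and also for the pullback of this class to any space. Adding a trivial sheet labeled by the basepoint defines $s\colon B_{j-1}(A)\to B_j(A)$, and
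\begin{equation}\label{eqStabilize}
s^*t_j(x)=t_{j-1}(x)+x_0.
\end{equation}
Put $Q_0(A_+)=\Oinf_0\Sinfp A$, and let $u\in(\Sinfp A)^0(A)$ be the tautological class. The classes $t_j(u)-ju_0$ define maps
\[
\beta_j\colon B_j(A)\to Q_0(A_+).
\]
By the Barratt--Priddy--Quillen theorem \cite{BP,Segal} and the description of the transfer in \cite{KP}, these are the restrictions of an integral homology equivalence $\hocolim_jB_j(A)\to Q_0(A_+)$.

\begin{lemma}\label{lemmaLimit}
If $F$ is a representable Mackey functor, then the maps $\beta_j$ induce a bijection
\[
F(Q_0(A_+))\to\lim_jF(B_j(A)).
\]
\end{lemma}

\begin{proof}
Write $B_j=B_j(A)$. We first show that $s^*\colon G(B_j)\to G(B_{j-1})$ is surjective for every Mackey functor $G$, following an argument of Dold \cite{Dold}. For $0\leq i\leq j$, let $\tau_{i,j}\colon G(B_i)\to G(B_j)$ be induced by the span
\[
B_j\twoheadleftarrow A^j_{h(\Sigma_i\times\Sigma_{j-i})}\to B_i.
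\]
The fiber of this cover is the set of $i$-element subsets of the $j$ sheets. After pulling back along $s$, the cover splits according to whether the subset contains the added sheet. Thus
\[
s^*\tau_{0,j}=\tau_{0,j-1}\qquad\text{and}\qquad s^*\tau_{i,j}=\tau_{i,j-1}+\tau_{i-1,j-1}s^*\quad\text{for }1\leq i\leq j-1.
\]
By induction on $i$, the image of $\tau_{i,j-1}$ is contained in the image of $s^*\colon G(B_j)\to G(B_{j-1})$. Since $\tau_{j-1,j-1}$ is the identity, $s^*$ is surjective.

The functor $F$ inverts integral homology equivalences. This is clear for $F=Y^0$, and for $F=[-,Z]$ it holds because a connected $H$-space is simple. By the Milnor sequence, the homomorphism in the statement is therefore surjective, and its kernel is $\lim^1Y^{-1}(B_j)$ or $\lim^1[B_j,\Omega Z]$, respectively. In each case the tower is a retract of the tower $G(B_j)$ for the Mackey functor $G=F(-\times S^1)$. It is thus a tower of surjections, and $\lim^1$ vanishes.
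\end{proof}

\begin{definition}
For a representable Mackey functor $F$ and $x\in F(A)$, let $\hat x\in F(Q_0(A_+))$ be the unique class with $\beta_j^*\hat x=t_j(x)-jx_0$ for all $j$. It exists by \eqref{eqStabilize} and Lemma \ref{lemmaLimit}.
\end{definition}

\begin{lemma}\label{lemmaHat}
Let $A$ and $A'$ be connected pointed spaces, let $F$ be representable, and let $x\in F(A)$.
\begin{enumerate}
\item\label{itemHatMap} If $f\colon F\to F'$ is a map of representable Mackey functors, then $\hat{f(x)}=f(\hat x)$.
\item\label{itemHatSpectrum} If $F=Y^0$, so that $x$ is a map $\Sinfp A\to Y$, then $\hat x$ is the restriction of $\Oinf x$ to $Q_0(A_+)$.
\item\label{itemHatSpan} If $\sigma$ is a span from $A'$ to $A$, then $\hat{\sigma^*x}=(\Oinf_0\sigma_*)^*\hat x$.
\end{enumerate}
\end{lemma}

\begin{proof}
\ref{itemHatMap}: The map $f$ is additive and commutes with each $t_j$, so both sides have the same restriction along every $\beta_j$.

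\ref{itemHatSpectrum}: By the definition of $\beta_j$, the class $\hat u$ is the inclusion of $Q_0(A_+)$ in $\Oinf\Sinfp A$. Now apply \ref{itemHatMap} to the map of Mackey functors induced by $x$.

\ref{itemHatSpan}: Let $k$ be the number of sheets of $\sigma$. The composite of the universal span from $B_j(A')$ to $A'$ with $\sigma$ is classified by a map $c\colon B_j(A')\to B_{jk}(A)$. Let $y$ be a class over $A$ in any Mackey functor. Then $c^*t_{jk}(y)=t_j(\sigma^*y)$ by functoriality, and $(\sigma^*y)_0=ky_0$ because $A$ is connected. Hence
\begin{equation}\label{eqSpan}
c^*\bigl(t_{jk}(y)-jk\,y_0\bigr)=t_j(\sigma^*y)-j(\sigma^*y)_0.
\end{equation}
For $y=u$ the class $\sigma^*u$ is the stable map $\sigma_*$, and \eqref{eqSpan} says that $\beta_{jk}\circ c\simeq\Oinf_0\sigma_*\circ\beta_j$. Using this, and then \eqref{eqSpan} with $y=x$, we obtain
\[
\beta_j^*(\Oinf_0\sigma_*)^*\hat x=c^*\beta_{jk}^*\hat x=\beta_j^*\hat{\sigma^*x}
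\]
for all $j$. The claim follows from Lemma \ref{lemmaLimit}.
\end{proof}

\begin{definition}
Let $Z$ be a space with transfers. For $A$ connected and $x\in[A,Z]$, define $\ell(x)\in(\Phi Z)^0(A)$ to be the composite
\[
\Sinfp A\to L\Sinfp A\cong\Phi Q_0(A_+)\xrightarrow{\Phi\hat x}\Phi Z.
\]
The \emph{logarithm} $\ell_Z\colon Z\to\Oinf\Phi Z$ is the map representing $\ell(\id_Z)$.
\end{definition}

\subsection{Properties of $\ell_Z$}

We now prove the first two parts of Theorem \ref{thmIntroSpaces}.

\begin{theorem}\label{thmLocal}
Let $X$ be a spectrum and let $Y$ be $T(n)$-local. Every map of Mackey functors $f\colon X^0\to Y^0$ is induced by a unique $g\in[X,Y]$.
\end{theorem}

\begin{proof}
Since $f(0)=0$, the map $\Oinf X\to\Oinf Y$ representing $f$ preserves base components. Let $g$ be the composite
\[
X\to LX\cong\Phi\Oinf_0X\xrightarrow{\Phi f}\Phi\Oinf_0Y\cong Y.
\]
If $f$ is induced by a map of spectra, then this composite recovers that map. This proves uniqueness.

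For existence, let $A$ be connected and let $x\colon\Sinfp A\to X$. By Lemma \ref{lemmaHat}\ref{itemHatMap} and \ref{itemHatSpectrum},
\[
f\circ\Oinf_0x\simeq\Oinf_0(f(x))\colon Q_0(A_+)\to\Oinf_0Y.
\]
Applying $\Phi$ gives $\Phi f\circ Lx=L(f(x))$, so $g\circ x=f(x)$. A class on a disconnected space is determined by its restrictions to the components, so $g$ induces $f$.
\end{proof}

\begin{theorem}\label{thmLog}
Let $Z$ be a space with transfers.
\begin{enumerate}
\item\label{itemLogTransfer} The map $\ell_Z$ preserves transfers.
\item\label{itemLogPeriodic} The map $\ell_Z$ is an isomorphism on $v_n$-periodic homotopy groups.
\item\label{itemLogUniversal} If $Y$ is $T(n)$-local, then every transfer-preserving map $f\colon Z\to\Oinf Y$ is homotopic to $\Oinf g\circ\ell_Z$ for a unique $g\in[\Phi Z,Y]$.
\end{enumerate}
\end{theorem}

\begin{proof}
\ref{itemLogTransfer}: Let $\sigma$ be a span from a connected space $A$ to $Z$. Applying $\Phi$ to Lemma \ref{lemmaHat}\ref{itemHatSpan} gives
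\[
\ell(\sigma^*\id_Z)=\ell(\id_Z)\circ\sigma_*=\sigma^*\ell_Z.
\]
When $\sigma$ is a map $x\colon A\to Z$, this reads $\ell(x)=\ell_Z\circ x$. When $\sigma=(A\xleftarrow{\pi}A'\xrightarrow{y}Z)$, it therefore reads $\ell_Z\circ\pi_!y=\pi_!(\ell_Z\circ y)$. The case of a disconnected base follows by restriction to components.

\ref{itemLogPeriodic}: By \ref{itemLogTransfer}, the class $\ell_Z$ vanishes at the basepoint, so $\ell_Z=\beta_1^*\hat{\ell_Z}$. By Lemma \ref{lemmaHat}\ref{itemHatSpectrum}, this means that $\ell_Z\simeq\Oinf_0(\ell(\id_Z))\circ\beta_1$. Identifying $L\Phi Z$ with $\Phi Z$, we have $L(\ell(\id_Z))=\Phi\,\hat{\id_Z}$, and thus
\[
\Phi\ell_Z=\Phi\,\hat{\id_Z}\circ\Phi\beta_1=\Phi(\beta_1^*\hat{\id_Z})=\Phi(\id_Z).
\]
So $\Phi\ell_Z$ is an equivalence.

\ref{itemLogUniversal}: Let $f'\colon\Sinfp Z\to Y$ be adjoint to $f$. By Lemma \ref{lemmaHat}\ref{itemHatMap} and \ref{itemHatSpectrum}, we have $f\circ\hat{\id_Z}\simeq\Oinf_0f'$. Applying $\Phi$ gives $\Phi f\circ\ell(\id_Z)=f'$, so we may take $g=\Phi f$. Conversely, applying $\Phi$ to $f\simeq\Oinf g\circ\ell_Z$ and using \ref{itemLogPeriodic} determines $g$.
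\end{proof}

\subsection{Deloopings of spaces with transfers}

Write $L_m^f$ for localization at $T(0)\vee\dotsb\vee T(m)$, where $T(0)=H\Q$, and $C_m^fX$ for the fiber of $X\to L_m^fX$. By $v_0$-periodic homotopy groups we mean rational homotopy groups.

We recall part of Bousfield's unstable theory \cite[Section 4]{Bousfield01}; see also \cite[Section 3]{Heuts}. Choose finite suspension spaces $V_1,\dotsc,V_{n+1}$ of types $1,\dotsc,n+1$ and of nondecreasing connectivity. Let $d$ be the degree of the first nonzero homotopy group of $V_{n+1}$. For $1\leq m\leq n+1$, Bousfield proves that a map of $d$-connected $p$-local spaces becomes an equivalence after $V_m$-nullification if and only if it is an isomorphism on $v_i$-periodic homotopy groups for all $0\leq i<m$.

\begin{definition}\label{defHeights}
Let $1\leq m\leq n$. A pointed space $Z$ is \emph{concentrated in heights $m,\dotsc,n$} if it is $p$-local and $d$-connected, $\Map_*(V_{n+1},Z)$ is contractible, and the $v_i$-periodic homotopy groups of $Z$ vanish for $i<m$.
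\end{definition}

Bousfield's theorem has two consequences for such spaces. First, a map between them is an equivalence if it is an isomorphism on $v_i$-periodic homotopy groups for $m\leq i\leq n$. Second, $L_{m-1}^f\Sigma^\infty Z=0$, because the $V_m$-nullification of $Z$ is contractible and the infinite loop spaces of $L_{m-1}^f$-local spectra are $V_m$-null.

For an $L_n^f$-local spectrum $X$, put
\[
X_{[m]}=\tau_{>d}\,C_{m-1}^fX.
\]
Since $C_{m-1}^fX$ is $L_n^f$-local and $V_{n+1}$ is $(d-1)$-connected, the space $\Oinf X_{[m]}$ is concentrated in heights $m,\dotsc,n$. The map $X_{[m]}\to X$ is a $T(i)$-equivalence for $i\geq m$.

\begin{lemma}\label{lemmaLift}
Let $Z$ be concentrated in heights $m,\dotsc,n$, and let $X$ be $L_n^f$-local. Every based map $f\colon Z\to\Oinf X$ lifts to $\Oinf X_{[m]}$, uniquely up to homotopy. If $Z$ has transfers and $f$ preserves them, then so does the lift.
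\end{lemma}

\begin{proof}
If $W$ is a $d$-connected spectrum with $L_{m-1}^fW=0$, then $[W,X_{[m]}]\to[W,X]$ is bijective. Taking $W=\Sigma^\infty Z$ gives the unique lift $\tilde f$.

By universality of $B_j(Z)$, the lift preserves transfers if the classes
\[
\tilde f\circ t_j(\id_Z)-t_j(\tilde f)\in X_{[m]}^0(B_j(Z))
\]
vanish. These classes restrict to zero on the retract $B_j(*)$, so they lie in $[W,X_{[m]}]$ for
\[
W=\Sigma^\infty\bigl(B_j(Z)/B_j(*)\bigr)=(\Sigma^\infty Z^j)_{h\Sigma_j}.
\]
The spectrum $\Sigma^\infty Z^j$ is a wedge of positive smash powers of $\Sigma^\infty Z$. Hence $W$ is $d$-connected and $L_{m-1}^f$-acyclic. The classes vanish in $[W,X]$ by assumption, so they are zero.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmIntroSpaces}]
Parts \ref{itemLocal} and \ref{itemLog} are Theorems \ref{thmLocal} and \ref{thmLog}.

\ref{itemEquiv}: The functor sends a $T(n)$-local spectrum $X$ to $\Oinf X_{[n]}$. By Lemma \ref{lemmaLift} and Theorem \ref{thmLocal}, the transfer-preserving maps $\Oinf X_{[n]}\to\Oinf Y_{[n]}$ correspond to $[X_{[n]},Y]\cong[X,Y]$. So the functor is fully faithful. If $Z$ has transfers and is concentrated in height $n$, then $\ell_Z$ lifts to a transfer-preserving map $Z\to\Oinf(\Phi Z)_{[n]}$. This is a $v_n$-periodic equivalence between spaces concentrated in height $n$, and hence an equivalence.

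\ref{itemTwo}: Write $\ell_i\colon Z\to\Oinf\Phi_iZ$ for the logarithm at height $i$. The composite
\[
Z\xrightarrow{\ell_n}\Oinf\Phi_nZ\to\Oinf L_{T(n-1)}\Phi_nZ
\]
preserves transfers. By Theorem \ref{thmLog}\ref{itemLogUniversal} at height $n-1$, it is homotopic to $\Oinf g\circ\ell_{n-1}$ for a map of spectra $g$. Let $X$ be the homotopy pullback of
\[
\Phi_nZ\longrightarrow L_{T(n-1)}\Phi_nZ\xleftarrow{\ g\ }\Phi_{n-1}Z.
\]
Then $X$ is $L_n^f$-local, and $X\to\Phi_iZ$ is a $T(i)$-equivalence for $i=n-1,n$. A choice of based homotopy gives a map $Z\to\Oinf X$ lifting both logarithms, which is therefore a $v_i$-periodic equivalence for $i=n-1,n$. Its lift $Z\to\Oinf X_{[n-1]}$ is an equivalence.
\end{proof}

\section{Covering maps and operations on finite complexes}\label{secIntegral}

We now allow all primes and all heights at once, and we restrict attention to finite complexes. For spectra $X$ and $Y$, let $\St(X,Y)$ be the group of stable operations $X^*\to Y^*$ on finite spectra. Let $\Tr(X,Y)$ be the group of natural transformations $X^0\to Y^0$ on finite complexes that commute with all transfers. Our goal is to show that the restriction map
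\[
\rho_Y\colon\St(X,Y)\to\Tr(X,Y)
\]
is bijective under the hypotheses of Theorem \ref{thmIntroOps}. Except in Section \ref{secFail}, $X$ is a fixed connective spectrum.

\subsection{Cyclic covers of prime degree}

\begin{lemma}\label{lemmaPrime}
Let $Y$ be any spectrum. An additive natural transformation $\theta\colon X^0\to Y^0$ on finite complexes that commutes with transfers along cyclic covers of prime degree commutes with all transfers.
\end{lemma}

\begin{proof}
Let $\pi\colon A'\to A$ be a finite cover of a connected finite complex, with monodromy group $G$. For $x\in X^0(A')$, put $\delta=\theta(\pi_!x)-\pi_!\theta(x)$. Given a prime $p$, choose a Sylow $p$-subgroup $P\leq G$, and let $q\colon B\to A$ be the cover with fiber $G/P$. The pullback of $\pi$ to $B$ has monodromy in $P$, so it is a disjoint union of towers of cyclic covers of degree $p$. H ence $q^*\delta=0$, and
\[
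q_!(1)\cdot\delta=q_!q^*\delta=0.
\]
The stable cohomotopy class $q_!(1)$ is the sum of $[G:P]$ and a nilpotent element. So $\delta$ is killed by an integer prime to $p$. As $p$ was arbitrary, $\delta=0$.
\end{proof}

\subsection{Detection by telescopes}

At a prime $p$, let $v_h\in MU_*$ be the coefficient of $x^{p^h}$ in the $p$-series, so that $v_0=p$, and put $I_{p,h}=(v_0,\dotsc,v_{h-1})$. A graded $MU_*$-module $N$ is \emph{Landweber exact} if $v_h$ acts injectively on $N/I_{p,h}N$ for all $p$ and $h$. A spectrum is Landweber exact if its homology theory is $N\otimes_{MU_*}MU_*(-)$ for such an $N$.

We use the following results from \cite{Landweber}. For a finite spectrum $W$, the module $MU_*W$ is finitely presented, and it has a finite filtration by subcomodules whose quotients are suspensions of the modules $MU_*/I_{p,h}$. If $N$ is Landweber exact, then $N\otimes_{MU_*}-$ is exact on finitely presented comodules.

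\begin{definition}
A spectrum is \emph{admissible} if it is Landweber exact, or has finite height and bounded torsion.
\end{definition}

\begin{example}
Suppose that $Y$ is a ring spectrum and $\pi_*Y$ is Noetherian. Then $Y_*W$ is a Noetherian module for every finite $W$, so $Y$ has bounded torsion. Thus $KO$ is admissible. So is $\TMF$, since its coefficients are Noetherian (see \cite{BR}) and it is $E(2)$-local at each prime.
\end{example}

\begin{definition}
A \emph{pointed telescope} is a map $S\to V\to T=v^{-1}V$, where $S$ is the sphere spectrum, $V$ is a finite $p$-local spectrum of type $n\geq1$ for some $p$ and $n$, and $v$ is a $v_n$-self-map. A spectrum $Y$ is \emph{separated} if, for every finite spectrum $W$, every nonzero $y\in Y_*W$ has nonzero image in $Y_*W\otimes\Q$ or in $Y_*(W\wedge T)$ for some pointed telescope $T$.
\end{definition}

\begin{prop}\label{propSeparated}
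Every admissible spectrum is separated.
\end{prop}

\begin{proof}
Let $y\in Y_*W$ be nonzero. We may assume that $y$ is a torsion element.

\emph{Finite height and bounded torsion:} Choose $p$ dividing the order of $y$. Since the $p$-power torsion of $Y_*W$ is bounded, the torsion element $y$ is not divisible by $p^c$ for large $c$. So $y$ has nonzero image in $Y_*(W\wedge V)$ for the type $1$ spectrum $V=S/p^c$.

Suppose inductively that $y$ has nonzero image $y'\in M=Y_*(W\wedge V)$ under a map $S\to V$, where $V$ is finite of type $n$. By the periodicity theorem \cite{HS}, $V$ has a $v_n$-self-map $v$. If no power of $v$ kills $y'$, then $v^{-1}V$ detects $y$. Otherwise, choose $c$ so that $v^c$ kills all $v$-power torsion in $M$. An equation $y'=v^cz$ would force $z$ to be $v$-power torsion, and hence $y'=0$. Thus $y'\notin v^cM$, and $y$ has nonzero image in $Y_*(W\wedge V/v^c)$. The spectrum $V/v^c$ has type $n+1$. By the thick subcategory theorem \cite{HS}, $Y$ annihilates all finite $p$-local spectra of sufficiently large type, so the process stops with a telescope that detects $y$.

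\emph{Landweber exact:} We first note that Landweber exact spectra have bounded torsion. Indeed, the finitely presented module $MU_*W$ and any given endomorphism of it are extended from a Noetherian polynomial subring over which $MU_*$ is flat. So the kernels of the iterates of a self-map stabilize on $MU_*W$. They are finitely presented subcomodules, and $N\otimes_{MU_*}-$ preserves them.

Now tensor a Landweber filtration of $MU_*W$ with the module $N$ defining $Y$. The leading term of $y$ is a nonzero element of some $N/I_{p,h}N$, and $h\geq1$ because $y$ is torsion. Put $N'=v_h^{-1}N_{(p)}$. This module is Landweber exact, and $N/I_{p,h}N$ injects into $N'/I_{p,h}N'$. So $y$ has nonzero image in the theory $Y'$ defined by $N'$. The theory $Y'$ has finite height and bounded torsion, so it is separated by the first case. A telescope that detects the image of $y$ also detects $y$.
\end{proof}

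\subsection{Brown--Comenetz duals}

Write $M^\vee=\Hom(M,\Q/\Z)$. The Brown--Comenetz dual $IU$ of a spectrum $U$ is defined by
\[
[W,IU]=\pi_0(W\wedge U)^\vee.
\]
For finite $W$, we have $II(Y\wedge W)\simeq IIY\wedge W$ and $(IIY)_*W=(Y_*W)^{\vee\vee}$. Writing $\overline Y$ for the cofiber of the canonical map $Y\to IIY$, we obtain short exact sequences
\begin{equation}\label{eqPure}
0\to Y_*W\to(IIY)_*W\to\overline Y_*W\to0.
\end{equation}
We take the use of $IIY$ as a hull that receives no phantom maps from \cite{CS}.

\begin{lemma}\label{lemmaClosure}
If $Y$ is admissible, then so are $IIY$ and $\overline Y$.
\end{lemma}

\begin{proof}
Suppose that $Y$ has finite height and bounded torsion. Finite height passes to $IIY$ and $\overline Y$ by the formulas above. Bounded torsion passes to $IIY$ because $(-)^{\vee\vee}$ is exact. For a self-map $v$ of a finite spectrum $W$, the kernel of $v^k$ in any homology theory is the image of the homology of the fiber of $v^k$. By \eqref{eqPure} applied to this fiber, the kernel of $v^k$ on $(IIY)_*W$ surjects onto its kernel on $\overline Y_*W$. So the latter kernels stabilize too.

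Suppose that $Y$ is defined by a Landweber exact module $N$. For finitely presented $M$, there is a natural isomorphism $(N\otimes_{MU_*}M)^{\vee\vee}\cong N^{\vee\vee}\otimes_{MU_*}M$. So $IIY$ and $\overline Y$ are defined by the modules $N^{\vee\vee}$ and $\overline N=N^{\vee\vee}/N$, and $N^{\vee\vee}$ is Landweber exact. Apply the snake lemma to multiplication by $v_h$ on
\[
0\to N/I_{p,h}N\to(N/I_{p,h}N)^{\vee\vee}\to\overline N/I_{p,h}\overline N\to0.
\]
It identifies the kernel of $v_h$ on the last term with the kernel of the map from $N/I_{p,h+1}N$ to its double dual, which is zero.
\end{proof}

\begin{prop}\label{propRetract}
If $Y$ is admissible, then $IIY$ is a retract of a product of spectra, each of which is either rational, or is a Brown--Comenetz dual that is $T(n)$-local for some $p$ and $n\geq1$.
\end{prop}

\begin{proof}
Put $E=IIY$, and consider the map
\[
j\colon E\to J=E_\Q\times\prod_TII(E\wedge T),
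\]
where $T$ ranges over representatives of the equivalence classes of pointed telescopes. By Lemma \ref{lemmaClosure} and Proposition \ref{propSeparated}, $E$ is separated. Hence $E_*W\to J_*W$ is injective for finite $W$, and so for all $W$ by passing to filtered colimits. Taking $W=IY$ and dualizing, we find that
\[
[J,E]=\pi_0(J\wedge IY)^\vee\longrightarrow\pi_0(E\wedge IY)^\vee=[E,E]
\]
is surjective. Thus $j$ has a retraction.

It remains to show that $II(E\wedge T)$ is $T(n)$-local when $T=v^{-1}V=L_n^fV$ with $V$ of type $n$. This spectrum is $U\wedge V$ for $U=II(L_n^fE)$. The spectrum $U$ is $p$-local and annihilates finite spectra of type $n+1$, so it is $L_n^f$-local. If $W$ is $T(n)$-acyclic, then $W\wedge DV$ is $T(i)$-acyclic for all $i\leq n$, where $DV$ is the Spanier--Whitehead dual. Therefore $[W,U\wedge V]=[W\wedge DV,U]=0$.
\end{proof}

\subsection{Stable operations}

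\begin{lemma}\label{lemmaFactors}
The map $\rho_Y$ is bijective if $Y$ is rational, or if $Y$ is a $T(n)$-local Brown--Comenetz dual.
\end{lemma}

\begin{proof}
Suppose that $Y$ is rational. Then $\St(X,Y)=\prod_i\Hom(\pi_iX,\pi_iY)$. Since $X$ is connective, these operations are detected on spheres, and $\rho_Y$ is injective. An element of $\Tr(X,Y)$ is additive, so it factors through
\[
X^0(-)\otimes\Q\cong\bigoplus_{i\geq0}H^i(-;\pi_iX\otimes\Q).
\]
It therefore suffices to consider additive operations $H^i(-;M)\to H^j(-;M')$, where $M$ and $M'$ are rational vector spaces. For $i=0$, such an operation is determined by its effect on a point. For $i>0$, it is given by a linear map $H_j(K(M,i);\Q)\to M'$ that vanishes on the unit and on decomposables for the Pontryagin product. This homology ring is generated by $M$ in degree $i$. In both cases the operation is zero unless $i=j$, when it is induced by a map of coefficients. So $\rho_Y$ is surjective.

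Suppose that $Y=IU$ is $T(n)$-local. Then $Y^0$ of any CW complex or CW spectrum is the inverse limit of $Y^0$ over its finite subcomplexes. It follows that $\St(X,Y)=[X,Y]$, and that natural transformations $X^0\to Y^0$ on finite complexes correspond bijectively to homotopy classes $\Oinf X\to\Oinf Y$. If such a transformation commutes with transfers on finite complexes, then it does so on all spaces, as one sees by restricting a cover to the finite subcomplexes of its base. Now apply Theorem \ref{thmLocal}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmIntroOps}]
Transfers are induced by stable maps, so \ref{itemStable} implies \ref{itemAll}. Conditions \ref{itemAll} and \ref{itemPrime} are equivalent by Lemma \ref{lemmaPrime}. It remains to show that $\rho_Y$ is bijective for admissible $Y$.

Both $\St(X,-)$ and $\Tr(X,-)$ preserve products and retracts. So $\rho_{IIY}$ is bijective by Proposition \ref{propRetract} and Lemma \ref{lemmaFactors}. By \eqref{eqPure} and Spanier--Whitehead duality, we have a commutative diagram with exact rows:
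\[
\begin{array}{ccccccc}
0&\longrightarrow&\St(X,Y)&\longrightarrow&\St(X,IIY)&\longrightarrow&\St(X,\overline Y)\\[4pt]
&&\big\downarrow{\scriptstyle\rho_Y}&&\big\downarrow{\scriptstyle\cong}&&\big\downarrow{\scriptstyle\rho_{\overline Y}}\\[4pt]
0&\longrightarrow&\Tr(X,Y)&\longrightarrow&\Tr(X,IIY)&\longrightarrow&\Tr(X,\overline Y).
\end{array}
\]
The left square shows that $\rho_Y$ is injective for every admissible $Y$. Since $\overline Y$ is admissible by Lemma \ref{lemmaClosure}, the map $\rho_{\overline Y}$ is injective as well. A diagram chase now shows that $\rho_Y$ is surjective.
\end{proof}

\begin{cor}\label{corRigid}
Let $Y$ be admissible and let $X$ be connective. Every isomorphism $X^0\cong Y^0$ on finite complexes that commutes with transfers is induced by an equivalence $X\simeq\tau_{\geq0}Y$.
\end{cor}

\begin{proof}
The isomorphism extends to a stable operation, which is induced by a map $X\to Y$ by Adams' representability theorem \cite{Adams71}. Evaluating on spheres shows that this map is an isomorphism on $\pi_k$ for $k\geq0$.
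\end{proof}

The transfer in $K$-theory is the direct image of vector bundles. In ordinary cohomology, suitable integer multiples of the components of the Chern character commute with direct images, since they come from maps $ku\to\Sigma^{2k}H\Z$. Complex cobordism has no classes of this kind.

\begin{cor}
Every natural transformation $KU^0(-)\to MU^k(-)$ on finite complexes that commutes with transfers is zero.
\end{cor}

\begin{proof}
By Theorem \ref{thmIntroOps} and \cite{Adams71}, it is induced by a map $ku\to\Sigma^kMU$. Its composite with $MU\to L_{K(n)}MU$ is null for $n\geq2$, because $ku$ is $K(n)$-acyclic. The spectrum $L_{K(n)}MU$ is Landweber exact with coefficients $(v_n^{-1}MU_*)^\wedge_{I_{p,n}}$ \cite{Hovey}, and $MU_*$ maps injectively to this ring modulo $I_{p,h}$ for $h\leq n$. By the Landweber filtration, every nonzero cobordism class of a finite complex is therefore detected in $L_{K(n)}MU$ for some $p$ and some $n\geq2$.
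\end{proof}

\subsection{The theorem does not extend to all theories of finite height}\label{secFail}

Bounded torsion alone is not enough for Theorem \ref{thmIntroOps}: Steenrod operations of positive degree vanish on $H^0(-;\F_p)$, so uniqueness fails for ordinary cohomology. We finish by showing that finite height alone is not enough either.

\begin{example}\label{exampleFail}
Fix $p$ and $m\geq1$. Let $E$ be the $MU$-module spectrum $E(m+1)/I_{p,m}$, with coefficients $\F_p[v_m,v_{m+1}^{\pm1}]$, and let $Y$ be the cofiber of $E\to v_m^{-1}E$. This spectrum has finite height. Let $y\in Y^k(*)$ be the image of $v_m^{-1}$, where $k=2(p^m-1)$. It is nonzero and has order $p$, so we obtain an additive operation
\[
\theta\colon H^0(A;\F_p)\to Y^k(A),\qquad a\mapsto a\cdot y.
\]

We claim that $\theta$ commutes with transfers on finite complexes. By Lemma \ref{lemmaPrime}, it suffices to show that $\pi_!(1)\cdot y=r\,y$ for every cyclic cover $\pi\colon A'\to A$ of prime degree $r$. Let $x\in MU^2(A)$ be the Euler class of the associated line bundle. It is nilpotent and satisfies $[r](x)=0$. By \cite{Quillen}, the image of $\pi_!(1)$ in $MU^0(A)$ is $\langle r\rangle(x)$, where $\langle r\rangle(t)$ is the power series $[r](t)/t$.

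If $r\neq p$, then $x$ vanishes after localizing at $p$, and $\pi_!(1)\cdot y=r\,y$. If $r=p$, then in the ring $v_m^{-1}MU^*(A)/I_{p,m}$ we have
\[
0=[p](x)=x^{p^m}(v_m+\text{nilpotent}).
\]
So $x^{p^m}=0$ and $\langle p\rangle(x)=v_mx^{p^m-1}$ in this ring. The class $1\in(v_m^{-1}E)^0(A)$ is killed by $I_{p,m}$, and hence
\[
\pi_!(1)\cdot v_m^{-1}=x^{p^m-1}\cdot1\in(v_m^{-1}E)^k(A).
\]
The right side comes from $E^k(A)$. Therefore $\pi_!(1)\cdot y=0=p\,y$, which proves the claim.

However, $\theta$ is not stable. The unit $S\to H\F_p$ factors through the inclusion of the bottom cell of a finite spectrum $V$ of type $m+2$. Since $Y^*(V)=0$, every stable operation sends $1\in H^0(*;\F_p)$ to zero, whereas $\theta(1)=y\neq0$.
\end{example}

\begin{remark}
The spectrum $Y$ in Example \ref{exampleFail} is $K(i)$-acyclic for all $i\neq m+1$. So in Theorem \ref{thmIntroSpaces}\ref{itemLocal} it matters that the target is $T(n)$-local, and not merely supported in one height. The class $y$ is both $v_m$-torsion and infinitely $v_m$-divisible. This is the behavior that bounded torsion rules out in the proof of Proposition \ref{propSeparated}.
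\end{remark}

\end{document}
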